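# Global Solutions for Supersonic Potential Flow past a Delta Wing with the Shock Detached from the Leading Edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady supersonic potential flow of a polytropic gas past a delta wing with diamond cross-section, and more generally past a symmetric pyramid. When no plane shock can attach to an edge, the bow shock is expected to meet the body only at the apex. In conical coordinates it is then a closed free boundary, which might degenerate into the Mach cone or fall onto the wing. Assuming that the faces are inclined to the stream at less than the detachment angle of a plane wedge, we prove that a solution of weak type with this pattern exists if and only if no edge admits an attached plane shock. This holds for every adiabatic exponent $\gamma>1$ and every supersonic Mach number, with no smallness assumption, and it includes subsonic leading edges. The shock is analytic, its cross-section is strictly convex, and the cross-flow behind it is subsonic everywhere. We also find the optimal Hölder exponent of the velocity at the edges.

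## 1. Introduction

The three-dimensional steady potential flow equations for a polytropic gas consist of conservation of mass and Bernoulli's law:
$$
\operatorname{div}(\rho\nabla\Phi)=0,\qquad c^2=\rho^{\gamma-1}=1+\frac{\gamma-1}{2}\big(M^2-|\nabla\Phi|^2\big).\tag{1.1}
$$
Here $U=\nabla\Phi$ is the velocity, $\rho$ the density, $c$ the sound speed, and $\gamma>1$. The incoming stream has $\rho=c=1$ and velocity $U_0=Me_3$ with $M>1$. Its Mach angle is $\mu=\arcsin(1/M)$. We place in this stream the delta wing
$$
K=\{x\in\mathbb R^3:\ |x_1|/b_1+|x_2|/b_2\le x_3\},\tag{1.2}
$$
with the slip condition on $\partial K$. Each face makes an angle $\delta$ with the stream, where $\tan\delta=b_1b_2/\sqrt{b_1^2+b_2^2}$.

The problem is invariant under dilations, so one looks for conical flows. Two shock patterns are expected. If the sweep is small and the wing is thin, the shock is attached along the leading edges. Attachment is impossible if an edge lies inside the Mach cone (a *subsonic* edge), or if its wedge angle is too large for the Mach number normal to it. The shock should then be a cone that surrounds the wing and touches it only at the apex.

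For a circular cone the problem is an ordinary differential equation, treated by Busemann [1] and Taylor–Maccoll [24]; see [8]. Perturbations of that flow were constructed by S. Chen [6] and Li–Witt–Yin [16], among others. The linearized flow past a thin delta wing was computed by Puckett [22], and Lighthill [17] derived formally the weak shock that replaces the Mach cone in such linearized fields. Chen–Yi [7] proved global existence for a delta wing in a perturbative regime of small sweep, where the shock is attached to the edges. For the Chaplygin gas, attached shocks were obtained by Long–Yi [20] and Han–Long–Yuan [14]. The work closest to ours is that of Long [19], who solved the detached problem for the wing (1.2) in a Chaplygin gas. Shocks in that gas are characteristic, so the detached shock is the Mach cone itself and there is no free boundary. For a polytropic gas, existence in the detached case has to our knowledge remained open, even for thin wings.

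We solve this problem for all $\gamma>1$, $M>1$, and $\delta<\delta_d$, where $\delta_d$ is the largest deflection produced by a plane shock. The condition we obtain on the edges is necessary and sufficient within the class of solutions considered. We treat zero incidence only. We do not address uniqueness, and we do not claim that the shock leaves the apex when $\delta$ exceeds $\delta_d$.

In §2 we formulate the free boundary problem and state the main theorem. The a priori estimates are proved in §3, existence in §4, and the optimal regularity at the edges in §5. In §6 we return to the three-dimensional flow.

## 2. Reformulation of the Wing Problem and Main Theorem

Points $\omega$ of the unit sphere are described by the polar angle $\theta$, measured from $e_3$, and the azimuth $y$. The corresponding unit vectors are $e_\theta$ and $e_y$.

### 2.1. Plane shocks

Let a plane shock through the origin have unit normal $\nu$ pointing upstream. Put $u_0=-U_0\cdot\nu$ and $u=-U\cdot\nu$. The tangential velocity is continuous, and
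$$
\rho u=u_0,\qquad \frac{u^2}{2}+\frac{\rho^{\gamma-1}-1}{\gamma-1}=\frac{u_0^2}{2}.\tag{2.1}
$$
With $u=u_0/\rho$, the left side of the second equation has $\rho$-derivative $(c^2-u^2)/\rho$, which changes sign once. Hence for $u_0>1$ there is exactly one root other than $\rho=1$. It satisfies $\rho>1$ and $u<c$. Set $J(u_0)=u_0-u>0$. Then, differentiating (2.1) for the second identity,
$$
U=U_0+J(u_0)\nu,\qquad (c^2-u^2)J'=uJ+\frac{c^2J}{u_0}.\tag{2.2}
$$
Expansion at $\rho=1$ gives
$$
J\to0,\qquad \frac{c^2-u^2}{J}\to\frac{\gamma+1}{2}\qquad\text{as }u_0\downarrow1.\tag{2.3}
$$

For $\mu<\sigma<\pi/2$, let $\Pi(\sigma,\Theta)$ be the plane shock with
$$\nu=(\cos\sigma\cos\Theta,\ \cos\sigma\sin\Theta,\ -\sin\sigma).$$
A point with $\theta<\pi/2$ is *strictly behind* it if $\nu\cdot\omega<0$, that is, if $\tan\theta\cos(y-\Theta)<\tan\sigma$. The downstream velocity has azimuth $\Theta$ and makes an angle $\Delta(\sigma)\in(0,\sigma)$ with $e_3$. We use a known property of the shock polar (see [9, §4] and the references there): there is $\sigma_d$ such that $\Delta$ increases from $0$ to its maximum $\delta_d$ on $(\mu,\sigma_d]$ and decreases to $0$ on $[\sigma_d,\pi/2)$.

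### 2.2. The body and its edges

A *symmetric pyramid* is the cone over a convex polygon in $\{x_3=1\}$ with two properties. It is invariant under reflection in two planes through the $x_3$-axis that meet at an angle $\pi/k$, for an integer $k\ge2$. Between these planes its surface is flat. The wing (1.2) and all regular pyramids are examples.

After a rotation, the sector between the two planes is $y_1\le y\le y_2$, where $-\pi/2<y_1\le0\le y_2<\pi/2$. The face in this sector and its outer normal are
$$
\theta=\theta_w(y)=\arctan\frac{\tan\delta}{\cos y},\qquad N=(\cos\delta,0,-\sin\delta).\tag{2.4}
$$
We assume $0<\delta<\delta_d$ throughout. The state behind $\Pi(\sigma,\Theta)$ satisfies $U\cdot N\ge0$ exactly on the nonempty compact set
$$
\mathcal A=\{(\sigma,\Theta):\ |\Theta|<\pi/2,\ \tan\Delta(\sigma)\cos\Theta\ge\tan\delta\}.
$$

**Lemma 2.1.** *There is $y_d=y_d(\gamma,M,\delta)\in(0,\pi/2)$ such that, for the ray through $(\theta_w(y),y)$, the following are equivalent:*

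*(a) $|y|\ge y_d$;*

*(b) some plane shock containing the ray has $U\cdot N\ge0$;*

*(c) some plane shock containing the ray has $U\cdot N=0$.*

*The shock in (b) can be chosen with $\Theta$ between $0$ and $y$.*

*Proof.* The plane $\Pi(\sigma,\Theta)$ contains the ray when
$$\tan\delta\,\tan y\,\sin\Theta=\tan\sigma-\tan\delta\cos\Theta.$$
On $\mathcal A$ the right side is positive, so $\Theta$ and $y$ are nonzero and have the same sign. Define
$$
\tan y_d=\min_{(\sigma,\Theta)\in\mathcal A,\ \Theta>0}\ \frac{\tan\sigma-\tan\delta\cos\Theta}{\tan\delta\,\sin\Theta}.\tag{2.5}
$$
Decreasing $\Theta$ to $0$ from a minimizer stays in $\mathcal A$ and sends the quotient to $+\infty$. Thus (a) and (b) are equivalent.

Given (b), rotate the plane about the ray until $\sigma\downarrow\mu$. Then $U\cdot N\to-M\sin\delta<0$, which gives (c). Finally, if $\Theta>y>0$, replace $\Theta$ by $2y-\Theta$. The new plane contains the ray and belongs to $\mathcal A$, so $0<2y-\Theta<y$. The case $y<0$ is symmetric. ∎

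An edge is called *attaching* if (c) holds for it. This is the usual wedge criterion in the plane normal to the edge. An edge with $\theta\le\mu$ lies in no plane shock, so it is not attaching.

### 2.3. The free boundary problem

Write $\Phi(x)=|x|\varphi(x/|x|)$, and let $\nabla$ now denote differentiation on the sphere. Set
$$
v=\nabla\varphi,\qquad U=\varphi\omega+v,\qquad W=\nabla^2\varphi+\varphi I,\qquad A=I-\frac{v\otimes v}{c^2},\qquad L=\frac{|v|}{c}.
$$
The derivative of $U$ along a tangent vector $e$ is $We$, and $\nabla_kW_{ij}$ is symmetric in all its indices. Equation (1.1) becomes
$$
\operatorname{div}(\rho v)+2\rho\varphi=0,\qquad\text{equivalently}\qquad A:W=0.\tag{2.6}
$$
It is elliptic where $L<1$. The incoming stream is $\varphi_0=M\cos\theta$, with $v_0=-M\sin\theta\,e_\theta$.

We shall vary the sector and the wall. Let $[a_1,a_2]$ be an interval and $\theta_w$ any smooth function on it with values in $(0,\pi/2)$. We call (2.4) the *flat wall*. For a function $\theta_s$ with $\theta_w<\theta_s<\pi/2$, put
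$$\Omega=\{\theta_w(y)<\theta<\theta_s(y),\ a_1<y<a_2\}.$$
Its boundary consists of the closed arcs $\Gamma_{\rm wall}$, $\Gamma_{\rm shock}$, and $\Gamma_i\subset\{y=a_i\}$. Let $n_i$ be the inner normal on $\Gamma_i$, a constant horizontal vector. Let $P_i=\Gamma_i\cap\Gamma_{\rm wall}$, and let $\beta_i<\pi$ be the angle of $\Omega$ at $P_i$. For the flat wall with $a_1\le0\le a_2$ we have $\beta_i\ge\pi/2$.

On $\Gamma_{\rm shock}$, let $\nu$ be the outer normal and $\tau$ the unit tangent in the direction of increasing $y$. Then
$$
u_0=-U_0\cdot\nu=\frac{M\sin^2\theta_s}{\sqrt{\sin^2\theta_s+\theta_s'^2}}.\tag{2.7}
$$

**Problem 2.1** (Free boundary problem). *Find $\theta_s\in C^{1,\alpha}([a_1,a_2])$ and $\varphi\in C^{1,\alpha}(\overline\Omega)$, for some $\alpha\in(0,1)$, such that $|v|^2<c^2$ in $\overline\Omega$, $\varphi=\varphi_0$ and $u_0>1$ on $\Gamma_{\rm shock}$, and*
$$
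\int_\Omega\rho\,(v\cdot\nabla\zeta-2\varphi\zeta)\,d\omega+M\int_{a_1}^{a_2}\zeta(\theta_s(y),y)\sin^2\theta_s\,dy=0\quad\text{for all }\zeta\in C^1(\overline\Omega).\tag{2.8}
$$
*A solution is of* weak type *if $\Gamma_{\rm shock}$ lies strictly behind $\Pi(\sigma_d,0)$.*

**Lemma 2.2.** *Every solution of Problem 2.1 has the following properties.*

*(i) The field $v$ is tangent to $\Gamma_{\rm wall}$, $\Gamma_1$, and $\Gamma_2$, and $v(P_i)=0$. On $\Gamma_{\rm shock}$, (2.2) holds, and $\theta_s'(a_i)=0$.*

*(ii) Even reflection in $\Gamma_1$ and $\Gamma_2$ extends the solution periodically in $y$. The extended shock is analytic, and $\varphi$ is analytic in the interior and up to the shock. All derivatives at the shock are bounded in terms of the $C^{1,\alpha}$ norms and positive lower bounds for $c$, $1-L$, $u_0-1$, and $\theta_s-\theta_w$.*

*(iii) The function $\varphi$ is smooth up to $\Gamma_{\rm wall}\setminus\{P_1,P_2\}$, and $|\nabla^kW|\le C_kr^{\alpha-1-k}$, where $r$ is the distance to $\{P_1,P_2\}$. Across a flat wall, $\varphi$ extends by reflection to an analytic solution.*

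*Proof.* Identity (2.8) contains (2.6), the slip conditions, and $\rho u=u_0$. Since $u_0>1$ and $L<1$, the trivial root of (2.1) is excluded, and (2.2) follows. At the ends of the shock, $(U-U_0)\cdot e_y=0$, so $\nu=e_\theta$. This proves (i) and justifies the reflections.

Near the shock, $\psi=\varphi_0-\varphi$ has $\psi_\theta<0$. In the coordinates $(\theta,y)$ it solves $\partial_im^i(\theta,\psi,D\psi)=m^0(\theta,\psi,D\psi)$. Here $(m^1,m^2)$ are the components of $\sin\theta\,(v_0-\rho v)$, the matrix $(\partial m^i/\partial\psi_j)$ is positive definite, and $m^i\psi_i=0$ on $\{\psi=0\}$.

The partial hodograph transform $\theta=h(\psi,y)$ of [15] gives a divergence equation with flux $(m^1-h_ym^2,\ h_\psi m^2)$, whose first component vanishes on $\{\psi=0\}$. The explicit factors $h_y$ and $h_\psi$ contribute only a skew matrix to the linearization. So this is an elliptic conormal problem on a fixed flat boundary. Difference quotients, Schauder estimates, and the analyticity theorem for elliptic boundary problems [21, §6.7] give (ii).

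Part (iii) follows from the Schauder estimates for the Neumann problem, rescaled near $P_i$ and applied to $\varphi-\varphi(P_i)=O(r^{1+\alpha})$. ∎

### 2.4. Main theorem

**Theorem 2.1.** *Let $\gamma>1$, $M>1$, and $0<\delta<\delta_d$. Problem 2.1 for the flat wall on $[y_1,y_2]$ has a solution of weak type if and only if*
$$
\max\{|y_1|,|y_2|\}<y_d.\tag{2.9}
$$
*Every such solution has the following properties.*

*(i) The shock satisfies $\theta_s>\sigma_0$, where $\sigma_0>\mu$ depends only on $(\gamma,M,\delta)$. It lies strictly behind the weak plane shock $\Pi(\sigma,0)$ with $\Delta(\sigma)=\delta$.*

*(ii) The shock is analytic and has positive curvature, and $\varphi$ is analytic in $\overline\Omega\setminus\{P_1,P_2\}$.*

*(iii) If $\beta_i>\pi/2$, then near $P_i$ the velocity is in $C^{0,\lambda}$ for every $\lambda<\pi/\beta_i-1$, and for no $\lambda>\pi/\beta_i-1$.*

### 2.5. Main strategies

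A family of solutions could degenerate in three ways: the shock could reach the Mach circle $\theta=\mu$, the cross-flow could become sonic, or the shock could reach the wall. Our estimates against these need the wall to be flat, so we cannot simply round the wing off to a circular cone. We proceed in three steps.

*Step 1.* We keep the plane of the face fixed and shrink the sector to $[ty_1,ty_2]$, proving estimates that are uniform in $t\in(0,1]$.

*Step 2.* For small $t$, the solutions are nearly axisymmetric. The wall can then be bent into a circular arc without losing the estimates.

*Step 3.* For the circular wall, the solutions in our class are an odd number of nondegenerate Taylor–Maccoll flows. The degree modulo $2$ gives a solution at $t=1$.

Several ingredients of Step 1 have predecessors. Barriers were used in [2, 5] to keep a diffracted shock off the upstream sonic circle for two model systems; our barriers are exact conical flows. The maximum principle for $L$ follows Elling–Liu [10, 11], and its interior conical form is known (see [18]). Arguments with extrema and level sets were applied to transonic shocks by Chen–Feldman–Xiang [4] and Elling [9]. The combination of a priori estimates and degree theory is used for self-similar shocks in [3, 11].

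## 3. A Priori Estimates

In this section the wall is flat, $a_i=ty_i$ with $0<t\le1$, and $(\varphi,\theta_s)$ solves Problem 2.1. Constants $C$ depend only on $(\gamma,M,\delta,y_1,y_2)$. Condition (2.9) is not assumed until §3.5.

### 3.1. Comparison with plane shocks

**Lemma 3.1.** *(i) $\varphi<\varphi_0$ in $\overline\Omega\setminus\Gamma_{\rm shock}$.*

*(ii) Let $(\sigma,\Theta)\in\mathcal A$ with $a_1\le\Theta\le a_2$, and let $\nu_*$ and $U_*$ be the normal and downstream velocity of $\Pi(\sigma,\Theta)$. If $\nu_*\cdot\omega\le0$ on $\Gamma_{\rm shock}$, then $\varphi\ge U_*\cdot\omega$ in $\Omega$, and $\nu_*\cdot\omega<0$ on $\Gamma_{\rm shock}$.*

*Proof.* For a constant vector $V$, put $z=(V\cdot\omega-\varphi)/\cos\theta$. The operator $f\mapsto A:(\nabla^2f+fI)$ annihilates $\varphi$, $V\cdot\omega$, and $\cos\theta$. So $z$ solves an elliptic equation with no zeroth-order term. It is not constant: otherwise $U$ would be a constant vector parallel to both $P_1$ and $P_2$, hence zero, whereas $\varphi>0$ on the shock. Moreover,
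$$
\cos\theta\,\partial_Nz=V\cdot N+z\sin\delta\ \text{ on }\Gamma_{\rm wall},\qquad \cos\theta\,\partial_{n_i}z=V\cdot n_i\ \text{ on }\Gamma_i.
$$
Since $\beta_i\ge\pi/2$, the vector $N$ points into $\overline\Omega$ at the corners as well.

For $V=U_0$, we have $z=0$ on the shock, $\partial_{n_i}z=0$, and $\partial_Nz<0$ at wall points where $z\le0$. The strong maximum principle and Hopf's lemma give (i).

For $V=U_*$, we have $z\le0$ on the shock, $V\cdot N\ge0$, and $V\cdot n_i\ge0$. In the same way $z$ has no positive maximum, so $z\le0$.

Suppose that $\nu_*\cdot\omega=0$ at $P\in\Gamma_{\rm shock}$. Then the shock is tangent to $\Pi(\sigma,\Theta)$ at $P$. This also holds at an endpoint $P\in\Gamma_i$. There the shock has tangent $n_i$, and $\nu_*\cdot n_i\ge0$ forces $\nu_*\cdot n_i=0$, so $z$ extends evenly across $\Gamma_i$. Both normals have negative third component, so $\nu(P)=\nu_*$ and $U(P)=U_*$. Thus $\nabla z(P)=0$ at a boundary maximum, contrary to Hopf's lemma. ∎

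**Proposition 3.1.** *The shock of a solution of weak type lies strictly behind every $\Pi(\sigma,\Theta)$ with $(\sigma,\Theta)\in\mathcal A$ and $a_1\le\Theta\le a_2$. In particular, (2.9) is necessary in Theorem 2.1.*

*Proof.* This set of parameters is connected, by the shape of $\Delta$, and it contains $(\sigma_d,0)$. The continuous function $\max_{\Gamma_{\rm shock}}\nu_*\cdot\omega$ is negative at $(\sigma_d,0)$, and by Lemma 3.1 it never vanishes on the set.

If $|a_i|\ge y_d$, Lemma 2.1 gives such a plane through $P_i$. The end of the shock on $\Gamma_i$ has larger $\theta$ than $P_i$, so it is in front of that plane, a contradiction. ∎

For the rest of §3 the solution is of weak type. Then $\tan\theta_s\cos y<\tan\sigma_d$. Lemma 3.1, formula (2.7), and Bernoulli's law with $|v|<c$ give
$$
\theta_s\le\frac\pi2-\frac1C,\qquad|\theta_s'|\le M,\qquad\frac1C\le\varphi\le M,\qquad\frac2{\gamma+1}\le c^2\le C.\tag{3.1}
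$$

### 3.2. Separation from the Mach cone

For $\sigma\in(\mu,\pi/2)$, let $\varphi^\sigma(\theta)$ be the Taylor–Maccoll solution of (2.6). Its data at $\theta=\sigma$ are $\varphi=M\cos\sigma$ and $\varphi'=-u$, where $u$ corresponds to $u_0=M\sin\sigma$.

**Lemma 3.2.** *There is a smooth function $\theta_c(\sigma)\in(\Delta(\sigma),\sigma)$ such that $\varphi^\sigma$ exists on $[\theta_c,\sigma]$ with $L<1$, and $(\varphi^\sigma)'$ is negative on $(\theta_c,\sigma]$ with a simple zero at $\theta_c$. No continuation to smaller $\theta>0$ with $L<1$ has another critical point. As $\sigma\downarrow\mu$, we have $\theta_c\to0$, and $\max_{[\theta_0,\sigma]}|\varphi^\sigma-\varphi_0|\to0$ for each $\theta_0\in(0,\mu)$.*

*Proof.* Drop the superscript, and let $R=\varphi\sin\theta+\varphi'\cos\theta$ be the velocity away from the axis. Then
$$
\varphi''+\varphi=-\frac{R}{(1-L^2)\sin\theta},\quad R'=-\frac{R\cot\theta}{1-L^2},\quad U_3'=-R'\tan\theta,\quad \tfrac12(|U|^2)'=\varphi'(\varphi''+\varphi).
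$$
Since $R(\sigma)=J\cos\sigma$, $R$ stays positive. At a critical point $\varphi>0$ and hence $\varphi''<0$, so there is at most one.

Let $\theta$ decrease from $\sigma$. While $\varphi'<0$, both $|\varphi'|$ and $|U|$ decrease and $c$ increases. Hence $L$ decreases, and
$$L'\ge\varphi/c>L\cot\theta,\tag{3.2}$$
where the last inequality is $R>0$. Also $R\sin\theta$ increases while $R\le M$. So $\varphi'$ vanishes at some $\theta_c>0$, which depends smoothly on $\sigma$. At that point $\tan\theta_c=R/U_3$. Since $R$ has increased and $U_3$ has decreased, $\theta_c>\Delta(\sigma)$.

By (3.2), $RL/\sqrt{1-L^2}$ is an increasing function of $\theta$. Therefore, by (2.3),
$$
RL\le k_\sigma:=\frac{uJ\cos\sigma}{\sqrt{c^2-u^2}}\bigg|_{\theta=\sigma}\longrightarrow0\qquad\text{as }\sigma\downarrow\mu.
$$
For $\sigma$ near $\mu$, the equation for $U_3$ gives $|U-U_0|\le CR$. So there are $\eta,l>0$, depending on $\theta_0$, such that $R\le\eta$ and $\theta\ge\theta_0$ imply $L\ge l$. When $k_\sigma<\eta l$ and $R(\sigma)<\eta$, continuity gives $\theta_c<\theta_0$ and $R\le k_\sigma/l$ on $[\theta_0,\sigma]$. The last assertion follows. ∎

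**Proposition 3.2.** *There is $\sigma_0=\sigma_0(\gamma,M,\delta)>\mu$ such that $\theta_s>\sigma_0$. Moreover, $u_0\ge1+1/C$ on $\Gamma_{\rm shock}$.*

*Proof.* Choose $\sigma_0$ so that $\theta_c(\sigma)<\delta$ on $(\mu,\sigma_0]$. By (2.7), $\sigma_1:=\min\theta_s>\mu$. Suppose that $\sigma_1\le\sigma_0$.

For $\mu<\sigma\le\sigma_1$, consider $w_\sigma=\varphi^\sigma-\varphi$ on $D_\sigma=\overline\Omega\cap\{\theta\le\sigma\}$. By Lemmas 3.1(i) and 3.2, $w_\sigma>0$ on $D_\sigma$, which may be empty, for $\sigma$ near $\mu$. On the other hand, $w_{\sigma_1}$ vanishes at a point of the shock. So there is a first $\sigma\le\sigma_1$ at which positivity fails. For this $\sigma$, $w_\sigma\ge0$ on $D_\sigma$, and $w_\sigma(P)=0$ at some $P$. The function $w_\sigma$ solves a linear elliptic equation. Being nonnegative, it obeys the strong maximum principle and Hopf's lemma at its zeros.

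If $\theta(P)=\sigma$, then $P$ is on the shock by Lemma 3.1(i), and the shock is tangent there to the circle $\theta=\sigma$. By (2.2), $\nabla w_\sigma(P)=0$. Hopf's lemma, after reflection if $P\in\Gamma_i$, shows that $w_\sigma$ vanishes near $P$. So we may assume $\theta(P)<\sigma$.

The strong maximum principle, again after reflection, then gives a zero of $w_\sigma$ on $\Gamma_{\rm wall}\cap\{\theta<\sigma\}$. But there $\partial_Nw_\sigma=(\varphi^\sigma)'\,e_\theta\cdot N<0$, because $\theta\ge\delta>\theta_c$. This contradicts $w_\sigma\ge0$.

Finally, put $v_\tau=v\cdot\tau$. On the shock, $L<1$ gives
$$1<M^2\sin^2\sigma_0<u_0^2+v_\tau^2<u_0^2+c^2-u^2.$$
By (2.3), the right side tends to $1$ as $u_0\downarrow1$. This bounds $u_0-1$ from below. ∎

### 3.3. Uniform ellipticity

Define the curvature $\kappa$ of the shock by $\partial_\tau\nu=\kappa\tau$. On the shock, $v=v_\tau\tau-u\nu$ and $\partial_\tau u_0=-\kappa v_\tau$. Differentiating $U=U_0+J\nu$ and using $A:W=0$, we obtain
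$$
W_{\tau\tau}=J\kappa,\qquad W_{\tau\nu}=-J'\kappa v_\tau,\qquad W_{\nu\nu}=\kappa\,\frac{2uJ'v_\tau^2-(c^2-v_\tau^2)J}{c^2-u^2}.\tag{3.3}
$$

**Lemma 3.3.** *$L^2\le1-1/C$ in $\overline\Omega$.*

*Proof.* Let $L$ attain its maximum at $P$. In this proof $L$ denotes the maximum value, which is positive, so $P$ is not $P_1$ or $P_2$. By reflection, we may regard $P$ as an interior point of the domain or of the shock. Put
$$m=1+\frac{\gamma-1}2L^2,\qquad Z=\frac12\big(m|U|^2-\varphi^2\big).$$
Since $2Z$ differs from $|v|^2-L^2c^2$ by a constant, $Z$ has a maximum at $P$. Also $\nabla Z=mWv-\varphi v$.

**1.** Let $P$ be interior. In an orthonormal frame whose first vector is $v/|v|$,
$$W_{11}=\varphi/m,\qquad W_{12}=0,\qquad W_{22}=-(1-L^2)W_{11}.$$
The symmetry of $\nabla W$ and the equation give $A:\nabla^2(\frac12|U|^2)=-(\nabla_vA):W+A:W^2$. At $P$,
$$
\begin{aligned}
-(\nabla_vA):W&=2L^2W_{11}(W_{11}-\varphi)+(\gamma-1)L^4W_{11}^2=0,\\
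A:\nabla^2(\tfrac12\varphi^2)&=-(2-L^2)\varphi^2+(1-L^2)|v|^2.
\end{aligned}
$$
Since $A:W^2\ge0$, we get $0\ge A:\nabla^2Z\ge\varphi^2-(1-L^2)|v|^2$. The bound follows from (3.1).

**2.** Let $P$ be on the shock. By Proposition 3.2, $u_0$ ranges over a fixed compact subset of $(1,M]$. If $v_\tau=0$, then $(1-L^2)c^2=c^2-u^2\ge1/C$. Otherwise, by (3.3),
$$0=\partial_\tau Z=v_\tau\big(m\kappa(J+uJ')-\varphi\big),$$
so $\varphi=m\kappa(J+uJ')$ and $\kappa>0$. Insert this, (3.3), and $v_\tau^2=c^2-u^2-(1-L^2)c^2$ into $\partial_\nu Z=m(v_\tau W_{\tau\nu}-uW_{\nu\nu})+\varphi u$. With (2.2), the result is
$$
0\le\partial_\nu Z=\frac{m\kappa c^2}{c^2-u^2}\Big((1-L^2)\big((c^2+u^2)J'+uJ\big)-\frac{c^2J}{u_0}\Big).
$$
Again $1-L^2\ge1/C$. ∎

### 3.4. Convexity of the shock

**Proposition 3.3.** *The horizontal velocity $(U_1,U_2)$ does not vanish in $\overline\Omega$. Its azimuth $\Theta$ equals $a_i$ on $\Gamma_i$, satisfies $a_1<\Theta<a_2$ elsewhere, and is nondecreasing in $y$ along $\Gamma_{\rm wall}$ and $\Gamma_{\rm shock}$. Moreover, $\kappa>0$ on $\Gamma_{\rm shock}$.*

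*Proof.* **1.** Consider $f=e^{-iy}(U_1+iU_2)$ on one period of the reflected solution, regarded as a cylinder. On the shock, $\operatorname{Re}f=J\,\nu\cdot e_\theta\cos\theta>0$. On the wall, $\operatorname{Im}f=v\cdot e_y=0$ forces $v=0$, and then $f=\varphi\sin\theta>0$. So $f$ has winding number zero on both boundary circles.

Locally, $(U_1,U_2)$ is the gradient of $\Phi(x_1,x_2,1)=\varphi/\cos\theta$. This is a nonconstant analytic solution of an elliptic equation with no zeroth-order term. At a critical point, its first nonconstant Taylor polynomial is harmonic after a linear change of variables. The zeros of $f$ are therefore isolated and have negative index, so there are none.

Define $\Theta=y+\arg f$, with $|\arg f|<\pi/2$ on the shock. On $\Gamma_i$, $f$ is real, and so $\Theta=a_i$.

**2.** By (1.1), $U_1$ and $U_2$ both solve $\operatorname{div}_x\big(\rho(I-U\otimes U/c^2)\nabla_xp\big)=0$. On functions homogeneous of degree zero, this is an elliptic equation on the sphere with principal part $\rho A:\nabla^2$. Hence $\Theta$ also solves an elliptic equation with no zeroth-order term.

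On the shock, $\Theta$ is the azimuth of $\nu$. On the wall, with unit tangent $\tau$, differentiating $U\cdot N=0$ gives $W_{\tau N}=0$. Thus
$$
\partial_\tau\Theta=\frac{\kappa\cos\theta}{\nu_1^2+\nu_2^2}\ \text{ on the shock},\qquad|\partial_\tau\Theta|=\frac{|W_{\tau\tau}|\,\varphi\sin\delta}{U_1^2+U_2^2}\ \text{ on the wall}.
$$
By (3.3) and $A:W=0$, on both arcs away from the corners we have, locally,
$$|\nabla\Theta|=O(|\partial_\tau\Theta|).\tag{3.4}$$
The function $\Theta$ is analytic and nonconstant. By (3.4) and Hopf's lemma, it has no local extremum in $\overline\Omega\setminus(\Gamma_1\cup\Gamma_2)$. So $a_1<\Theta<a_2$ there.

For $a_1<\lambda<a_2$, every component of $\{\Theta>\lambda\}\subset\overline\Omega$ contains a local maximum and therefore meets $\Gamma_2$. Hence this set is connected and contains $\Gamma_2$. Likewise, $\{\Theta<\lambda\}$ is connected and contains $\Gamma_1$.

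Suppose that $P$ precedes $Q$ on the shock or on the wall, with $\Theta(P)>\lambda>\Theta(Q)$. Then there are disjoint paths in $\overline\Omega$ from $P$ to $\Gamma_2$ and from $Q$ to $\Gamma_1$. This is impossible in a closed disc. The monotonicity follows, and $\kappa\ge0$.

**3.** Suppose that $\kappa(P)=0$, and let $\lambda=\Theta(P)$. The leading Taylor polynomial $H$ of $\Theta-\lambda$ at $P$ has degree $k\ge2$ and is harmonic after a linear change of variables. By (3.4), $H$ does not vanish along the tangent line of the shock. It therefore changes sign across $k$ rays in the inner half-plane.

If $P\in\Gamma_i$, the reflected function $\Theta-a_i$ changes sign only across $\Gamma_i$, a contradiction. Otherwise, monotonicity makes $k$ odd, so at least four sectors of alternating sign meet at $P$. Join two consecutive negative sectors by an arc in $\{\Theta<\lambda\}$ and close it through $P$. This Jordan curve separates two positive sectors, contrary to the connectedness of $\{\Theta>\lambda\}$. ∎

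### 3.5. Separation from the wing

**Proposition 3.4.** *If (2.9) holds, then $\ell:=\theta_s-\theta_w\ge1/C$.*

*Proof.* In an eigenframe of $A$, the equation gives
$$(1-L^2)|W|^2\le-2\det W.\tag{3.5}$$
Also $dU_1\wedge dU_2=\cos\theta\,\det W\,d\omega$. Stokes' theorem applies by Lemma 2.2(iii). With Lemma 3.3 and Proposition 3.3, it yields
$$
\int_\Omega|W|^2d\omega\le C\Big|\oint_{\partial\Omega}(U_1^2+U_2^2)\,d\Theta\Big|\le Ct.\tag{3.6}
$$

By (2.9) and Lemma 2.1, $U\cdot N<0$ behind every plane shock through a point of the face with $y_1\le y\le y_2$. The same holds in the limit of zero strength. By compactness there is $\eta>0$, independent of $t$, such that $U\cdot N\le-\eta$ at $(\theta_s(y),y)$ whenever $\ell(y)\le\eta$.

On the wall $U\cdot N=0$. For such $y$, therefore, $\eta^2\le\ell(y)\int|W|^2d\theta$. By (3.6),
$$\int_{\{\ell\le\eta\}}\frac{dy}{\ell(y)}\le Ct.$$
By (3.1), $\ell$ has a uniform Lipschitz constant $\Lambda$. Suppose that $\ell_0=\min\ell\le\eta/2$. Then $\ell\le\eta$ on an interval of length $k_0t$ adjacent to a minimum point, where $k_0=\frac12\min\{y_2-y_1,\eta/\Lambda\}$. Hence $\log(1+\Lambda k_0t/\ell_0)\le Ct$, that is,
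$$\ell_0\ge\frac{\Lambda k_0t}{e^{Ct}-1}.$$
The right side has a positive lower bound for $0<t\le1$. ∎

## 4. Global Existence of Solutions of the Free Boundary Problem

Assume (2.9). By Sard's theorem, choose a regular value $\delta'\in(\delta,\delta_d)$ of $\theta_c$. For $0<t\le1$ and $0\le s\le1$, consider Problem 2.1 with
$$
a_i=ty_i,\qquad\theta_w(y)=(1-s)\arctan\frac{\tan\delta}{\cos y}+s\delta'.\tag{4.1}
$$
We look for solutions that satisfy
$$
c^2>\varepsilon,\quad L^2<1-\varepsilon,\quad u_0>1+\varepsilon,\quad\theta_s-\theta_w>\varepsilon,\quad\tan\theta_s\cos y<\tan\sigma_d\tag{4.2}
$$
on $\overline\Omega$ or $[a_1,a_2]$, as appropriate. Denote by (4.2)′ the corresponding non-strict inequalities.

Since $\theta_c(\mu+)=0$ and $\theta_c(\sigma_d)>\delta_d$, the set
$$\Sigma=\{\sigma\le\sigma_d:\ \delta\le\theta_c(\sigma)\le\delta'\}$$
is compact in $(\mu,\sigma_d)$. Using §3, fix $\varepsilon>0$ so that the first four inequalities hold with $2\varepsilon$ in place of $\varepsilon$ for two families: all solutions of weak type with $s=0$, and the flows $\varphi^\sigma$, $\sigma\in\Sigma$, with wall $\theta=\theta_c(\sigma)$.

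### 4.1. Hölder estimate for the velocity

We use the following theorem [13, Theorem 12.3], whose proof applies to continuous $W^{1,2}_{\rm loc}$ maps. If a bounded map $f$ of a plane domain into $\mathbb R^2$ satisfies
$$|Df|^2\le-K_1\det Df+K_2,\tag{4.3}$$
then it is locally Hölder continuous. The exponent depends only on $K_1$. The norm depends only on $K_1$, $K_2$, $\sup|f|$, and the distance to the boundary.

**Lemma 4.1.** *There are $\alpha_0\in(0,1)$ and $C$, independent of $(t,s)$, such that every solution satisfying (4.2)′ has $\|v\|_{C^{\alpha_0}(\overline\Omega)}+\|\theta_s'\|_{C^{\alpha_0}}\le C$.*

*Proof.* Put $V=(v\cdot e_\theta,v\cdot e_y)$ and $\xi=(\theta-\theta_w)/(\theta_s-\theta_w)$. The coordinates $(\xi,y)$ are uniformly bi-Lipschitz, by (2.7). The derivative of $V$ in the frame $(e_\theta,e_y)$ is $W+O(1)$. So (3.5) gives (4.3) for $V$ in these coordinates, and $V\in W^{1,2}$ by Lemma 2.2. Inequality (4.3) persists, with new constants, for $f=T(\theta,y,V)$ whenever $T$ has bounded derivatives and $\det T_V$ has a positive lower bound.

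First take $f=(V_1-\theta_w'V_2/\sin\theta_w,\ V_2)$. Then $f_1=0$ on $\xi=0$, and $f_2=0$ on $y=a_i$. Reflect across these sides, extending the vanishing component oddly and the other evenly. This preserves (4.3) and produces a map on $(-1,1)\times\mathbb R$. We obtain the estimate for $\xi\le2/3$, independently of $t$.

On the shock, in complex notation,
$$V+M\sin\theta=J(M\sin\theta\cos\chi)\,e^{i\chi},$$
where $\chi$ is the angle from $e_\theta$ to $\nu$, and $\cos\chi\ge1/M$. Choose a smooth function $j\ge j_0>0$ on $\mathbb R$ that equals $J$ on $[1+\varepsilon,M]$. Choose a smooth nondecreasing function $h$ with $h=0$ near $0$ and $h(j_0)=1$. The maps
$$S_\theta(re^{i\chi})=\big(r+(j(M\sin\theta\cos\chi)-j_0)h(r)\big)e^{i\chi}$$
are orientation-preserving diffeomorphisms of $\mathbb C$ that preserve the real axis.

Put $z_1+iz_2=S_\theta^{-1}(V+M\sin\theta)$. On the shock, $z$ lies on the arc $\{j_0e^{i\chi}:\cos\chi\ge1/M\}$, which is part of a smooth graph $z_1=k(z_2)$. Take $f=(z_1-k(z_2),z_2)$. Now $f_1=0$ on $\xi=1$ and $f_2=0$ on $y=a_i$, so the same reflections give the estimate for $\xi\ge1/3$. The bound for $\theta_s'$ follows from $\nu=(v-v_0)/|v-v_0|$. ∎

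### 4.2. The nonlinear map and its linearization

The angles $\beta_i$ of the family (4.1) are bounded away from $\pi$. Fix $\alpha\in(0,\alpha_0)$ smaller than all the numbers $\pi/\beta_i-1$. Let $Q=[0,1]\times[y_1,y_2]$ and $X=C^{1,\alpha}(Q)$. Let $Y$ be the Banach space of functionals
$$\zeta\mapsto\int_Q(G\cdot D\zeta+g\zeta),\qquad G\in C^\alpha(Q;\mathbb R^2),\quad g\in C(Q),$$
with the quotient norm. It contains the integrals of $\zeta$ over $\{\xi=1\}$ against $C^\alpha$ densities.

A function $\hat\varphi\in X$ with $0<\hat\varphi(1,\cdot)<M$ determines a shock by $M\cos\theta_s(ty)=\hat\varphi(1,y)$. Fix a smooth nondecreasing function $\eta(\xi)$ with $\eta=0$ on $[0,\frac12]$ and $\eta(1)=1$. Map $(\xi,y)\in Q$ to the point with azimuth $ty$ and polar angle
$$\theta_w+\varepsilon\xi+(\theta_s-\theta_w-\varepsilon)\eta(\xi).$$
Use this map to transfer $\hat\varphi$ and the test functions to $\Omega$. The left side of (2.8) then defines a smooth map $F(\hat\varphi,t,s)\in Y$ on the open set given by (4.2). Its zeros are the solutions that satisfy (4.2).

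**Lemma 4.2.** *At each zero, $D_{\hat\varphi}F:X\to Y$ is Fredholm of index zero.*

*Proof.* A variation $\dot\varphi\in X$ moves the shock by $\dot\theta_s=-\dot\varphi(1,\cdot)/(M\sin\theta_s)$. At a fixed point of the sphere, it changes $\varphi$ by $w=\dot\varphi-\eta\dot\theta_s\varphi_\theta$. On the shock, $w=-J\,\nu\cdot e_\theta\,\dot\theta_s$, so the normal displacement is $-w/J$. Since $\eta\varphi_\theta$ is smooth, $\dot\varphi\mapsto w$ is an automorphism of $X$.

At a zero of $F$, the variation of the test function contributes nothing. The motion of the shock contributes the normal displacement times $(\rho v-v_0)\cdot\nabla\zeta-2(\rho-1)\varphi\zeta$. Here $\rho v-v_0=(\rho-1)v_\tau\tau$ and $(\rho-1)/J=1/u$. The derivative is therefore
$$
\begin{aligned}
B(w,\zeta)={}&\int_\Omega\rho\Big(A\nabla w\cdot\nabla\zeta-\frac{\varphi w}{c^2}\,v\cdot\nabla\zeta+\frac{2\varphi\zeta}{c^2}\,v\cdot\nabla w-2\Big(1-\frac{\varphi^2}{c^2}\Big)w\zeta\Big)\\
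&-\int_{\Gamma_{\rm shock}}\frac wu\,(v_\tau\partial_\tau\zeta-2\varphi\zeta).
\end{aligned}\tag{4.4}
$$
The function $b=v_\tau/u$ vanishes at the ends of the shock. Extend it smoothly so that it vanishes on $\Gamma_1\cup\Gamma_2$ and near the wall. Then
$$\int_{\Gamma_{\rm shock}}bw\,\partial_\tau\zeta=\int_\Omega d(bw)\wedge d\zeta.$$
Up to a compact operator, $B$ is thus the form $\int_Q(\mathsf aDw\cdot D\zeta+w\zeta)$, where $\mathsf a\in C^\alpha(Q)$ has positive definite symmetric part. At the four vertices $\mathsf a$ is symmetric. In the metric $\mathsf a^{-1}$, the angles there are $\beta_1,\beta_2,\pi/2,\pi/2$, because $A=I$ at $P_i$ and $A$ is diagonal at the ends of the shock.

This form defines an isomorphism $X\to Y$. Lax–Milgram gives a unique $H^1$ solution for each element of $Y$. Its $C^{1,\alpha}$ regularity follows by Campanato's method of freezing coefficients [12, Chapter III], once the frozen problems have gradient regularity of order greater than $\alpha$. Away from the vertices, they are interior or oblique problems with smooth solutions. At a vertex of angle $\beta$, subtract the linear function $l$ with $\mathsf aDl=G$ there. After a linear change of variables, what remains is a harmonic function in a sector with zero Neumann data. It has an expansion $\sum_{k\ge0}c_kr^{k\pi/\beta}\cos(k\pi\chi/\beta)$, so its gradient is $O(r^{\pi/\beta-1})$, and $\pi/\beta-1>\alpha$. ∎

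### 4.3. Thin sectors

**Lemma 4.3.** *There is $t_0\in(0,1)$ such that the following hold for $t=t_0$.*

*(i) For every $s$, each solution satisfying (4.2)′ satisfies (4.2).*

*(ii) For $s=1$, $F$ has an odd number of zeros, and $D_{\hat\varphi}F$ is invertible at each.*

*Proof.* **1.** Take solutions satisfying (4.2)′ with $t\to0$. By Lemma 4.1, along a subsequence, $\varphi$ and $v$ converge uniformly in the coordinates $(\xi,y)$ to functions of $\xi$. Since $v\cdot e_y$ and $\theta_s'$ vanish at $y=a_i$, they tend to zero uniformly. The shock tends to a circle $\theta=\sigma\le\sigma_d$, and the wall to a circle $\theta=\bar\theta\in[\delta,\delta']$.

Divide (2.8) by $t$ and take $\zeta=\zeta(\theta)$. The limit is an elliptic axisymmetric solution with shock angle $\sigma$ and $\varphi'(\bar\theta)=0$. By Lemma 3.2, $\bar\theta=\theta_c(\sigma)$, so $\sigma\in\Sigma$. The limit thus satisfies all five inequalities strictly. This proves (i) for all small $t$.

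**2.** Let $s=1$. The reflected solution is smooth up to the wall $\theta=\delta'$. By Lemmas 4.1 and 2.2(ii), $\partial_\tau b$ is bounded independently of $t$. In (4.4), integrate $bw\,\partial_\tau w$ by parts and use the trace inequality along meridians. This gives, uniformly in $t$,
$$B(w,w)\ge C^{-1}\|\nabla w\|_{L^2}^2-C\|w\|_{L^2}^2.$$
If $w$ vanishes somewhere on each curve $\xi=\text{const}$, then $\|w\|_{L^2}\le Ct\|\nabla w\|_{L^2}$. For small $t$, such a $w$ with $B(w,w)=0$ must be zero.

Rotations about the axis preserve the problem. Hence $w=\varphi_y$ satisfies $B(w,\zeta)=0$ whenever $\zeta$ vanishes on $\Gamma_1\cup\Gamma_2$. As $w$ itself vanishes there, $w=0$. Differentiating $\varphi=\varphi_0$ along the shock then shows that $\theta_s$ is constant.

So the zeros of $F$ are exactly the flows $\varphi^\sigma$ with $\sigma<\sigma_d$ and $\theta_c(\sigma)=\delta'$. Their number is odd, because $\delta'$ is a regular value and $\theta_c(\mu+)<\delta'<\theta_c(\sigma_d)$.

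**3.** Let $w$ be in the kernel at such a flow. The coefficients of (4.4) do not depend on $y$, so $w$ minus its mean in $y$ is also in the kernel. By Step 2, $w=w(\theta)$. The two linearized shock conditions determine $w(\sigma)$ and $w'(\sigma)$ from $\dot\theta_s$, so $w=\dot\theta_s\,\partial_\sigma\varphi^\sigma$. The wall condition reads
$$0=w'(\delta')=-\dot\theta_s\,(\varphi^\sigma)''(\delta')\,\theta_c'(\sigma).$$
The last two factors are nonzero, so $w=0$. Lemma 4.2 gives the invertibility. ∎

### 4.4. Existence of solutions of Problem 2.1

Choose a smoothly parametrized path $(t,s)(\lambda)$, $0\le\lambda\le1$. It runs from $(t_0,1)$ to $(t_0,0)$ with $t$ fixed, and then to $(1,0)$ with $s=0$. Let $\mathcal Z\subset X\times[0,1]$ be the zero set of $F$ along this path.

The set $\mathcal Z$ is compact. Indeed, by Lemma 4.1 any sequence in it has a subsequence converging in $X\times[0,1]$, and the limit is a solution satisfying (4.2)′. If $t=t_0$, the limit satisfies (4.2) by Lemma 4.3(i). If $s=0$, it is of weak type by Lemma 3.1(ii), and then satisfies (4.2) by the choice of $\varepsilon$.

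We finish with the degree modulo $2$ of Smale [23], in finite-dimensional form. Suppose that $\mathcal Z$ has no point with $\lambda=1$. By compactness and Lemma 4.2, there is a finite-dimensional subspace $E\subset Y$ with $E+\operatorname{ran}D_{\hat\varphi}F=Y$ on $\mathcal Z$. Near $\mathcal Z$, the set $F^{-1}(E)$ is a smooth manifold of dimension $\dim E+1$, with boundary in $\{\lambda=0\}$. Take a compact neighborhood of $\mathcal Z$ in this manifold.

The preimage there of a sufficiently small regular value in $E$ is a compact one-dimensional manifold with boundary in $\{\lambda=0\}$. By Lemma 4.3(ii), it has an odd number of boundary points, which is impossible. Hence $F(\cdot,1,0)$ has a zero, and this is a solution of weak type.

Together with Lemma 2.2 and Propositions 3.1–3.3, this proves Theorem 2.1 except for part (iii).

## 5. Optimal Regularity near the Edges

*Proof of Theorem 2.1(iii).* Let $\beta=\beta_i>\pi/2$ and $\lambda_*=\pi/\beta-1$. Note that $\lambda_*<\pi/(2\beta)$. Use geodesic polar coordinates $(r,\chi)$ at $P_i$, with $\chi=0$ on $\Gamma_i$ and $\chi=\beta$ on the wall.

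By Proposition 3.3, $p=U\cdot n_i$ vanishes on $\chi=0$ and is positive for $r>0$, $0<\chi\le\beta$. By Step 2 of its proof and Lemma 2.2(iii), $p$ solves an equation $\mathcal Lp=0$ with no zeroth-order term. As $r\to0$, the principal part of $\mathcal L$ tends to the Laplacian, and its first-order coefficients are $o(1/r)$.

On the wall, $W$ is diagonal in the polar frame, with $W_{\chi\chi}=-(1-L^2)W_{rr}$. The components of $n_i$ in that frame tend to $(\sin\beta,\cos\beta)$. Therefore
$$\mathcal Bp:=r^{-1}p_\chi+(\cot\beta+o(1))\,p_r=0\qquad\text{on }\chi=\beta.$$

For $0<\lambda<\lambda'<\pi/(2\beta)$ and small $\epsilon>0$, put $h_\pm=r^\lambda(\sin\lambda\chi\pm\epsilon\cos\lambda'\chi)$. Then
$$
\begin{aligned}
\mathcal Lh_\pm&=r^{\lambda-2}\big(\mp\epsilon(\lambda'^2-\lambda^2)\cos\lambda'\chi+o(1)\big),\\
\mathcal Bh_\pm&=r^{\lambda-1}\Big(\frac{\lambda\sin((\lambda+1)\beta)}{\sin\beta}+O(\epsilon)+o(1)\Big).
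\end{aligned}
$$

If $\lambda<\lambda_*$, then $h_+>0$, $\mathcal Lh_+<0$, and $\mathcal Bh_+>0$ in a small sector $0<r\le r_0$. The maximum principle gives $0\le p\le Ch_+$, and rescaled Schauder estimates give $|\nabla p|\le Cr^{\lambda-1}$. Since $A:W=0$, we have $|W|\le C|\nabla p|$ near $P_i$. Hence $U\in C^{0,\lambda}$.

If $\lambda$ is slightly larger than $\lambda_*$, then $\mathcal Lh_->0$ and $\mathcal Bh_-<0$ for $0<r\le r_0$. Also $h_-<0$ near $\chi=0$, so $p\ge kh_-$ on $r=r_0$ for some $k>0$. The maximum principle extends this inequality to the sector. Thus $p\ge k'r^\lambda$ on the wall, with $k'>0$, while $p(P_i)=0$. Since $\lambda$ can be arbitrarily close to $\lambda_*$, no larger Hölder exponent is possible. ∎

## 6. Existence and Regularity of Global Solutions of the Wing Problem

Let $K$ be a symmetric pyramid. Its edges are the images, under the reflections, of the rays through those $P_i$ with $y_i\ne0$. By Lemma 2.1, condition (2.9) says exactly that no edge is attaching.

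Reflect the solution of Theorem 2.1 around the axis. Put $\Phi=|x|\varphi(x/|x|)$ behind the shock and $\Phi=Mx_3$ ahead of it. By (2.8), this is a weak solution of (1.1) with the slip condition. The section of the shock by $\{x_3=1\}$ is a simple closed curve of positive curvature, so it bounds a strictly convex domain. At an edge where $K$ has dihedral angle $2\vartheta$, we have $\beta_i=\pi-\vartheta$. We have thus proved the following.

**Theorem 6.1.** *Let $\gamma>1$ and $M>1$. Let $K$ be the delta wing (1.2), or any symmetric pyramid, with faces inclined at an angle $\delta<\delta_d$ to the stream. If no edge is attaching, then (1.1) with the slip condition has a Lipschitz weak solution $\Phi$ in $\mathbb R^3\setminus K$, homogeneous of degree one, with the following properties.*

*(i) The flow has a single shock, ahead of which $\Phi=Mx_3$. The density increases strictly across the shock.*

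*(ii) The shock is the cone over a closed analytic curve of positive curvature. It encloses $K$ and the Mach cone, and meets them only at the apex.*

*(iii) Behind the shock, the cross-flow is uniformly subsonic, and $\Phi$ is analytic up to the boundary away from the edges and the apex.*

*(iv) At an edge with dihedral angle $2\vartheta$, away from the apex, the velocity is directed along the edge. It is Hölder continuous there with every exponent less than $\vartheta/(\pi-\vartheta)$, and with no exponent greater than this number.*

*If some edge is attaching, then Problem 2.1 for $K$ has no solution of weak type.*

In particular, the solution exists for every wing (1.2) with $\delta<\delta_d$ whose edges are subsonic or sonic, that is, with $\max\{b_1,b_2\}\le(M^2-1)^{-1/2}$.

## References

[1] A. Busemann. Drücke auf kegelförmige Spitzen bei Bewegung mit Überschallgeschwindigkeit. *Z. Angew. Math. Mech.* 9:496–498, 1929.

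[2] G.-Q. Chen, X. Deng, and W. Xiang. Shock diffraction by convex cornered wedges for the nonlinear wave system. *Arch. Ration. Mech. Anal.* 211:61–112, 2014.

[3] G.-Q. Chen and M. Feldman. *The Mathematics of Shock Reflection-Diffraction and von Neumann's Conjectures*. Princeton University Press, 2018.

[4] G.-Q. Chen, M. Feldman, and W. Xiang. Convexity of self-similar transonic shocks and free boundaries for the Euler equations for potential flow. *Arch. Ration. Mech. Anal.* 238:47–124, 2020.

[5] G.-Q. Chen, Q. Wang, and S. Zhu. Global solutions of a two-dimensional Riemann problem for the pressure gradient system. arXiv:2008.10635.

[6] S. Chen. A free boundary problem of elliptic equation arising in supersonic flow past a conical body. *Z. Angew. Math. Phys.* 54:387–409, 2003.

[7] S. Chen and C. Yi. Global solutions for supersonic flow past a delta wing. *SIAM J. Math. Anal.* 47:80–126, 2015.

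[8] R. Courant and K. O. Friedrichs. *Supersonic Flow and Shock Waves*. Interscience, 1948.

[9] V. Elling. Weak-type bow shocks. arXiv:2611.28698.

[10] V. Elling and T.-P. Liu. The ellipticity principle for selfsimilar polytropic potential flow. arXiv:math/0509332.

[11] V. Elling and T.-P. Liu. Supersonic flow onto a solid wedge. *Comm. Pure Appl. Math.* 61:1347–1448, 2008.

[12] M. Giaquinta. *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*. Princeton University Press, 1983.

[13] D. Gilbarg and N. S. Trudinger. *Elliptic Partial Differential Equations of Second Order*. Springer, 2001.

[14] M. Han, B. Long, and H. Yuan. Supersonic flow of a Chaplygin gas past a conical wing with Λ-shaped cross sections. arXiv:2603.10401.

[15] D. Kinderlehrer and L. Nirenberg. Regularity in free boundary problems. *Ann. Scuola Norm. Sup. Pisa* (4) 4:373–391, 1977.

[16] J. Li, I. Witt, and H. Yin. On the global existence and stability of a three-dimensional supersonic conic shock wave. arXiv:1110.0626.

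[17] M. J. Lighthill. The shock strength in supersonic "conical fields". *Philos. Mag.* (7) 40:1202–1223, 1949.

[18] B. Long. Comparison principles for 3-D steady potential flow in spherical coordinates. arXiv:2411.06105.

[19] B. Long. Global solutions for supersonic flow of a Chaplygin gas past a conical wing with a shock wave detached from the leading edges. arXiv:2503.03406.

[20] B. Long and C. Yi. Supersonic flow of Chaplygin gas past a delta wing. arXiv:2012.13596.

[21] C. B. Morrey. *Multiple Integrals in the Calculus of Variations*. Springer, 1966.

[22] A. E. Puckett. Supersonic wave drag of thin airfoils. *J. Aeronaut. Sci.* 13:475–484, 1946.

[23] S. Smale. An infinite dimensional version of Sard's theorem. *Amer. J. Math.* 87:861–866, 1965.

[24] G. I. Taylor and J. W. Maccoll. The air pressure on a cone moving at high speeds. *Proc. Roy. Soc. London A* 139:278–311, 1933.
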